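# Curved analogues of conformally invariant operators: the remaining cases

Claude

*Autonomous unpublished manuscript*

**Abstract.** In even dimension $n\ge4$, each finite-dimensional irreducible representation $\mathbb V$ of the conformal algebra determines an invariant operator on the sphere, from the first to the last bundle of its BGG sequence. These are the operators left undecided by the existence theorem of Eastwood and Slovák. We prove that such an operator has a curved analogue only when $\mathbb V$ is trivial. This completes the classification of the invariant linear operators between irreducible bundles that extend to all conformal manifolds. The proof combines translation with non-normal tractor connections, and applies to all irreducible $|1|$-graded geometries.

## 1. The problem and the results

Which conformally invariant linear differential operators on the sphere extend to natural conformally invariant operators on all manifolds? Such an extension is called a *curved analogue*. We consider complex irreducible bundles, and manifolds carry orientations and spin structures where needed.

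The flat operators are classified [BC, ES]. For $n=2m\ge4$, take a dominant integral weight of $\mathfrak{so}(n+2,\mathbb C)$,
$$\lambda=(\lambda_0,\dots,\lambda_m),\qquad \lambda_0\ge\dots\ge\lambda_{m-1}\ge|\lambda_m|.$$
There is an invariant operator $L_\lambda$ of order $n+2\lambda_0$ from the first to the last bundle of the associated Bernstein–Gelfand–Gelfand (BGG) sequence. We call it the *longest operator*.

### Best previous results

* Eastwood and Slovák [ES], building on Eastwood and Rice [ER], proved that for $n\ge3$ every flat invariant operator between irreducible bundles has a curved analogue, except possibly the operators $L_\lambda$ in even dimensions.
* Graham, Jenne, Mason and Sparling [GJMS] constructed a curved analogue of $L_0=\Delta^{m}$.
* Graham [G] proved that $\Delta^3$ has no curved analogue when $n=4$. Gover and Hirachi [GH] proved this for all $L_{(j,0,\dots,0)}=\Delta^{m+j}$ with $j\ge1$.

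This leaves every longest operator on a non-scalar tensor or spinor bundle. The semi-holonomic Verma module method of [ES] cannot decide these cases, since it also fails for $L_0$, which has a curved analogue. I know of no later solution. The literature is cited from memory.

### New results

**Theorem A.** *Let $n\ge4$ be even. In any signature, $L_\lambda$ has no curved analogue if $\lambda\neq0$.*

Together with [ES] and [GJMS], this gives the classification.

**Corollary B.** *A nonzero invariant linear differential operator between irreducible bundles on $S^n$, $n\geq 3$, fails to have a curved analogue if and only if $n$ is even and it is a multiple of some $L_\lambda$ with $\lambda\ne0$.*

For example, $\lambda=(j+\frac12,\frac12,\dots,\frac12,\pm\frac12)$ with $j\ge0$ gives the $(n+2j+1)$-st power of the Dirac operator. So in even dimension $n\geq4$, **the conformal odd powers of the Dirac operator exist exactly in orders less than $n$**.

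Theorem A is a special case of Theorem C in §2, which also covers almost Grassmannian, almost quaternionic, Lagrangian, spinorial and exceptional structures.

### Method

Návrat [N] constructs a nonstandard operator by translating through a tractor bundle. His key step is to give up normality and add an endomorphism-valued one-form to the tractor connection.

We also use translation, and obtain an obstruction from a variation of the coframe, which can be written as a similar change of connection. A curved analogue must respond consistently to every change of the tractor connection by a Lie algebra valued one-form, whether or not the result is normal. We take these changes to be an arbitrary one-form times a parallel adjoint tractor (§3). Translating the response to the de Rham complex gives an invariant factorisation of a nonstandard operator through $d$ (§4). No such factorisation exists (§5).

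The translation step is due to Jantzen and Zuckerman, as used in [ER, ES]. Linearising the covariance law at the flat structure is familiar from the study of stress tensors in conformal field theory.

## 2. Setting and the general theorem

Let $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$ be a real $|1|$-graded Lie algebra with simple complexification. Let $H$ be its grading element, $K$ its Killing form, and $\mathfrak p=\mathfrak g_0\oplus\mathfrak g_1$. We regard $\mathfrak g_0$-modules as $\mathfrak p$-modules on which $\mathfrak g_1$ acts trivially. In particular, $\mathfrak g_{-1}=\mathfrak g/\mathfrak p$. Conformal geometry is the case $\mathfrak g=\mathfrak{so}(p+1,q+1)$.

### The flat model

We work on the open cell $\mathfrak g_{-1}\subset G/P$, with coordinate $x$. For a finite-dimensional $\mathfrak p$-module $W$, let $\Omega^j(W)$ denote the smooth $W$-valued $j$-forms on this cell. Put $\Omega^j=\Omega^j(\mathbb C)$.

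For $s=s_{-1}+s_0+s_1\in\Omega^0(\mathfrak g)$, view $s_{-1}$ as a vector field and define
$$D_s\psi=\mathcal L_{s_{-1}}\psi-(s_0+s_1)\psi,\qquad \psi\in\Omega^j(W).$$
On $\Omega^0(W)$ this is the fundamental derivative, and there
$$D_{fs}=fD_s\quad\text{for every function }f. \tag{1}$$

For $X\in\mathfrak g$ put $\tilde X(x)=e^{-\operatorname{ad}x}X$. The usual action of $\mathfrak g$ on forms with values in a homogeneous bundle is
$$X\cdot\psi=-D_{\tilde X}\psi .$$
An operator is *invariant* if it commutes with this action. Since $\mathfrak g_{-1}$ acts by translations, invariant differential operators have constant coefficients. For $X\in\mathfrak p$ and $\sigma\in\Omega^0(W)$ we have $(X\cdot\sigma)(0)=X(\sigma(0))$.

Let $\mathbb V$ be a finite-dimensional $\mathfrak g$-module. The flat tractor connection on $\Omega^0(\mathbb V)$ is $\nabla=d+dx\,\cdot$, and its parallel sections are $\tilde v(x)=e^{-x}v$. The definitions give
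$$X\cdot\tilde v=\tilde X\tilde v=\widetilde{Xv}.$$

From now on, $\mathbb V$ is complex and irreducible. The first bundle of its BGG sequence has the irreducible fibre $E=\mathbb V/\mathfrak g_1\mathbb V$. Let $\sigma_v\in\Omega^0(E)$ be the projection of $\tilde v$. These sections span $E$ at every point, and
$$X\cdot\sigma_v=\sigma_{Xv}. \tag{2}$$

### Curved analogues

Let $G_0$ be the simply connected group with Lie algebra $\mathfrak g_0$. A $G_0$-structure is given locally by a coframe $\theta$, that is, a pointwise invertible $\mathfrak g_{-1}$-valued one-form. The flat coframe is $\theta_0=dx$. Let $F$ be a finite-dimensional complex irreducible $\mathfrak g_0$-module.

**Definition.** A *curved analogue* of an invariant operator $L:\Omega^0(E)\to\Omega^0(F)$ assigns to each local coframe $\theta$ a linear differential operator $L_\theta$, such that $L_{\theta_0}=L$ and:

1. the order is bounded, and the coefficients are smooth functions of a finite jet of $\theta$;
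2. $L_{\varphi^*\theta}(\varphi^*\sigma)=\varphi^*(L_\theta\sigma)$ for local diffeomorphisms $\varphi$;
3. $L_{a\theta}(a\sigma)=aL_\theta\sigma$ for $G_0$-valued functions $a$.

In conformal geometry, $\theta$ is an orthonormal coframe of a metric, and condition 3 expresses covariance under frame rotations and rescalings. The definition therefore includes all conformally invariant operators given by universal polynomial formulas in the metric, its inverse, the volume form, Clifford multiplication, the Levi-Civita connection and its curvature.

### Verma modules

In algebraic statements we complexify without changing notation, and write $\mathfrak n$ for the complexification of $\mathfrak g_{-1}$. Put
$$M(W)=U(\mathfrak g)\otimes_{U(\mathfrak p)}W\cong S(\mathfrak n)\otimes W.$$
The functionals on $\Omega^0(W)$ that depend on a finite jet at $0$ form the $\mathfrak g$-module $M(W^*)$. A nonzero invariant operator thus transposes to a nonzero homomorphism. The transpose of $d:\Omega^0\to\Omega^1$ is the multiplication map
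$$d^\vee:M(\mathfrak n)=S(\mathfrak n)\otimes\mathfrak n\longrightarrow S(\mathfrak n)=M(\mathbb C).$$

Choose a Cartan subalgebra in $\mathfrak g_0$ and positive roots that include the roots of $\mathfrak g_1$. Let $\rho$ be their half-sum, and put $w\cdot\mu=w(\mu+\rho)-\rho$ for $w$ in the Weyl group. Write $M(\mu)=M(W)$ when $W$ is irreducible with highest weight $\mu$. We use four standard facts.

* **(F1)** The Casimir element acts on $M(\mu)$ by $|\mu+\rho|^2-|\rho|^2$. A nonzero homomorphism $M(\mu)\to M(\lambda)$ forces $\mu=w\cdot\lambda$ for some $w$ (Harish-Chandra; see [H]).
* **(F2)** If $W$ is irreducible with highest weight $\mu$, the irreducible module with highest weight $\mu+\nu$ occurs in $W\otimes W'$ at most $\dim W'_\nu$ times.
* **(F3)** If $w\cdot0$ is $\mathfrak g_0$-dominant, it is the highest weight of a summand of $\Lambda^{\ell(w)}\mathfrak n$ (Kostant [K]).
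* **(F4)** The $\mathfrak g_0$-module $\mathfrak n$ is irreducible, and $S^2\mathfrak n$ has at most two irreducible summands (Schmid [S]).

Let $\lambda$ be the highest weight of $\mathbb V^*$, and hence of $E^*$. If $L:\Omega^0(E)\to\Omega^0(F)$ is invariant and nonzero, then by (F1) the highest weight of $F^*$ is $w\cdot\lambda$ for a unique $w$. We call $k=\ell(w)$ the *level* of $L$. It is the position of $F$ in the BGG sequence.

The weight $\rho-w\rho$ is the sum of the $k$ positive roots made negative by $w^{-1}$. Since $w\cdot\lambda$ is $\mathfrak g_0$-dominant, these are all roots of $\mathfrak g_1$. Therefore
$$(w\cdot0)(H)=-k,\qquad (\lambda-w\cdot\lambda)(H)=(\lambda-w\lambda)(H)+k\ \ge\ k. \tag{3}$$
Up to scale, the operators of levels $0$ and $1$ are the identity and the first BGG operator.

**Theorem C.** *Let $\mathbb V$ be nontrivial and irreducible, let $E=\mathbb V/\mathfrak g_1\mathbb V$, and let $F$ be irreducible. No nonzero invariant operator $L:\Omega^0(E)\to\Omega^0(F)$ of level $k\ge2$ has a curved analogue.*

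## 3. Varying the tractor connection

In §§3–4, $L$ is a nonzero invariant operator of level $k\geq1$ with a curved analogue $L_\theta$.

**Lemma 1.** *$L\sigma_v=0$ for all $v\in\mathbb V$.*

*Proof.* By (2), the map $v\mapsto(L\sigma_v)(0)$ is a $\mathfrak p$-homomorphism $\mathbb V\to F$. It therefore factors through $E$. By (3), $H$ acts on $E$ and $F$ by different scalars, so the map is zero. Since $L$ has constant coefficients and $\sigma_v(x+y)=\sigma_{e^{-x}v}(y)$, we get $(L\sigma_v)(x)=(L\sigma_{e^{-x}v})(0)=0$. ∎

For any $\phi\in\Omega^1(\mathfrak g)$, consider the tractor connection $\nabla+t\phi$. In general it is not normal and has torsion. Nevertheless, its soldering form $\theta_0+t\phi_{-1}$ is a coframe near any given point for small $t$. So we may define
$$B(\phi,\sigma)=\frac{d}{dt}\Big|_{t=0}L_{\theta_0+t\phi_{-1}}\sigma .$$
By condition 1, this is a bilinear differential operator. We extend it complex-linearly in $\phi$.

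**Lemma 2.** *The map $B:\Omega^1(\mathfrak g)\otimes\Omega^0(E)\to\Omega^0(F)$ is $\mathfrak g$-equivariant, and*
$$B(\nabla s,\sigma)=D_sL\sigma-LD_s\sigma\qquad\text{for all }s\in\Omega^0(\mathfrak g). \tag{4}$$

*Proof.* Write $L'_\theta[h]=\frac d{dt}\big|_{t=0}L_{\theta+th}$. Differentiate condition 2 along the flow of $s_{-1}$, differentiate condition 3 along $a=\exp(-ts_0)$, and add. For every coframe $\theta$ this gives
$$L'_\theta[D_s\theta]=D_sL_\theta-L_\theta D_s. \tag{5}$$
Note that $D_s$ does not depend on $\theta$. At the flat coframe,
$$D_s\theta_0=ds_{-1}-[s_0,dx]=(\nabla s)_{-1},$$
which proves (4).

For $s=\tilde X$ we have $\nabla s=0$, so $D_{\tilde X}\theta_0=0$. Substituting $\theta=\theta_0+th$ in (5) gives
$$t\,L'_{\theta_0+th}[D_{\tilde X}h]=[D_{\tilde X},L_{\theta_0+th}].$$
Differentiating at $t=0$ yields
$$L'_{\theta_0}[D_{\tilde X}h]=[D_{\tilde X},L'_{\theta_0}[h]].$$
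Thus $h\otimes\sigma\mapsto L'_{\theta_0}[h]\sigma$ is equivariant. So is $\phi\mapsto\phi_{-1}$, because it is induced by the $\mathfrak p$-homomorphism $\mathfrak g\to\mathfrak g/\mathfrak p$. ∎

Let $X_i$ and $X^i$ be $K$-dual bases of $\mathfrak g$. The Casimir element $\sum_i X_iX^i$ acts on $\mathbb V$ by the scalar
$$c=|\lambda+\rho|^2-|\rho|^2,$$
which is nonzero exactly when $\mathbb V$ is nontrivial.

**Proposition 3.** *There is an equivariant map $Q:\Omega^1\otimes\mathbb V\to\Omega^0(F)$, differential in the one-form, such that*
$$Q(df\otimes v)=c\,L(f\sigma_v) \tag{6}$$
*for all functions $f$ and all $v\in\mathbb V$.*

*Proof.* Set
$$Q(\alpha\otimes v)=\sum_iB\big(\alpha\,\tilde X_i,\ \sigma_{X^iv}\big).$$
The tensor $\sum_iX_i\otimes X^i$ is invariant. The maps $B$, $\alpha\otimes X\mapsto\alpha\tilde X$ and $X\otimes v\mapsto\sigma_{Xv}$ are equivariant. Hence $Q$ is equivariant.

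Since $\tilde X_i$ is parallel, $df\,\tilde X_i=\nabla(f\tilde X_i)$. Applying (4) and Lemma 1, then (1) and (2), we obtain
$$Q(df\otimes v)=-\sum_iL\big(D_{f\tilde X_i}\sigma_{X^iv}\big)=\sum_iL\big(f\sigma_{X_iX^iv}\big)=c\,L(f\sigma_v).\qquad∎$$

## 4. Translation to the de Rham complex

**Proposition 4.** *If $\mathbb V$ is nontrivial, there is a vector $u\in S^{k-1}\mathfrak n\otimes\mathfrak n\subset M(\mathfrak n)$ with $\mathfrak g_1u=0$ and $d^\vee u\ne0$.*

*Proof.* Let $N=M(F^*)\otimes\mathbb V$. Viewing elements of Verma modules as jet functionals, define
$$q:N\to M(\mathfrak n),\qquad q(\xi\otimes v)(\alpha)=\xi\big(Q(\alpha\otimes v)\big).$$
This is a $\mathfrak g$-homomorphism because $Q$ is equivariant.

Near $0$, every section of $E$ is a finite sum of sections $f\sigma_v$. Since $L$ is nonzero with constant coefficients, $L(f\sigma_v)(0)\neq0$ for some $f$ and $v$. As $c\neq0$, equation (6) shows that
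$$d^\vee\circ q\neq0.$$

The tensor identity gives $N\cong M(F^*\otimes\mathbb V)$. Hence $N$ has a finite filtration whose quotients are induced from the irreducible $\mathfrak g_0$-summands of $F^*\otimes\mathbb V$. Every weight of $\mathbb V$ can be written as $-w(\lambda-\beta)$, where $\beta$ is a possibly empty sum of positive roots. By (F2), each quotient therefore has highest weight
$$w\cdot\lambda-w(\lambda-\beta)=w(\rho+\beta)-\rho$$
for such a $\beta$. Its Casimir eigenvalue is
$$|\rho+\beta|^2-|\rho|^2=2(\rho,\beta)+|\beta|^2,$$
which is positive unless $\beta=0$. The case $\beta=0$ occurs at most once, by (F2), because the extremal weight $-w\lambda$ has multiplicity one.

Decompose $N$ into generalised eigenspaces of the Casimir element. By the preceding paragraph, the summand $N_0$ for the eigenvalue zero is either $0$ or isomorphic to $M(w\cdot0)$.

The Casimir element acts on $M(\mathfrak n)$ by a scalar. This scalar is zero, because $d^\vee$ is a nonzero map to $M(\mathbb C)$. So $q$ vanishes on all summands other than $N_0$. It follows that $N_0\cong M(w\cdot0)$ and that $d^\vee q$ is nonzero on its highest weight generator.

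Let $u$ be the image of this generator under $q$. Then $\mathfrak g_1u=0$ and $d^\vee u\neq0$. By (3), $Hu=-ku$, so $u\in S^{k-1}\mathfrak n\otimes\mathfrak n$. ∎

## 5. Nonstandard operators do not factor invariantly through $d$

Let $A_a$ and $A^a$ be $K$-dual bases of $\mathfrak g_0$. Define $T\in\operatorname{End}(\mathfrak n\otimes\mathfrak n)$ by
$$T(x\otimes y)=\sum_a[A_a,x]\otimes[A^a,y].$$
It commutes with $\mathfrak g_0$ and with the interchange of the two factors. Write $T_{ij}$ for its action in slots $i,j$ of $\mathfrak n^{\otimes k}$. Because $T$ commutes with $\mathfrak g_0$,
$$[T_{ij},\,T_{il}+T_{jl}]=0\qquad\text{for distinct }i,j,l. \tag{7}$$

Choose a compact real form of $\mathfrak g$ containing $iH$. Its intersection with $\mathfrak g_0$ is a real form of $\mathfrak g_0$ and preserves a positive definite Hermitian product on $\mathfrak n$. Taking $A_a,A^a$ in this real form shows that every $T_{ij}$ is self-adjoint.

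For $Z\in\mathfrak g_1$, let $\iota_Z$ denote contraction of the first slot with $K(Z,\cdot)$. These functionals exhaust $\mathfrak n^*$. Invariance of $K$ gives
$$\iota_ZT(x\otimes y)=-[[Z,x],y]. \tag{8}$$

Identify $S^j\mathfrak n$ with the symmetric tensors by $x^j\mapsto x^{\otimes j}$. Then $d^\vee$ becomes symmetrisation, which is an orthogonal projection. On $\mathfrak n^{\otimes k}$ put
$$J=\sum_{j=2}^kT_{1j}.$$

**Lemma 5.** *Let $k\geq2$ and $Z\in\mathfrak g_1$. For $p\in S^k\mathfrak n\subset M(\mathbb C)$ and $u\in S^{k-1}\mathfrak n\otimes\mathfrak n\subset M(\mathfrak n)$,*
$$Zp=-\frac k2\,\iota_ZJp,\qquad Zu=-\frac{k-1}2\,\iota_Z(J+T_{1k})u.$$

*Proof.* By linearity it suffices to take $p=x^k$ and $u=x^{k-1}\otimes y$. Commuting $Z$ to the right gives
$$Zx^k=\binom k2x^{k-2}[[Z,x],x],$$
$$Z(x^{k-1}\otimes y)=\binom{k-1}2x^{k-3}[[Z,x],x]\otimes y+(k-1)\,x^{k-2}\otimes[[Z,x],y].$$
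The first term on the last line is absent when $k=2$. By (8), the first expression equals $-\frac k2\iota_ZJp$, and the second equals
$$-(k-1)\,\iota_Z\Big(\frac12\sum_{j=2}^{k-1}T_{1j}+T_{1k}\Big)u.\qquad∎$$

**Lemma 6.** *On $S^2\mathfrak n$ we have $T^2=aT+b$ for real numbers $a,b$ with $b\neq0$.*

*Proof.* By (F4), the self-adjoint operator $T$ has at most two eigenvalues on $S^2\mathfrak n$. It suffices to show that neither is zero.

Suppose $T$ kills an irreducible summand $W\subset S^2\mathfrak n$. By Lemma 5, $\mathfrak g_1$ kills $W\subset M(\mathbb C)$, which gives a nonzero map $M(W)\to M(\mathbb C)$. By (F1) and (3), the highest weight of $W$ is $w'\cdot0$ with $\ell(w')=2$. By (F3), $W$ also occurs in $\Lambda^2\mathfrak n$, so it occurs at least twice in $\mathfrak n\otimes\mathfrak n$. This contradicts (F2), because the weight spaces of $\mathfrak n$ are root spaces and have dimension one. ∎

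In the conformal case Lemma 6 can also be seen directly. If $\eta$ is the flat metric, then up to a nonzero factor
$$T(x\otimes y)=x\otimes y+y\otimes x-\eta(x,y)\,\eta^{-1}.$$
The eigenvalues on $S^2\mathfrak n$ are $2$ and $2-n$.

**Proposition 7.** *Let $k\ge2$. If $u\in S^{k-1}\mathfrak n\otimes\mathfrak n\subset M(\mathfrak n)$ satisfies $\mathfrak g_1u=0$, then $d^\vee u=0$.*

*Proof.* Put $p=d^\vee u$. Then $\mathfrak g_1p=0$ as well, so Lemma 5 gives
$$Jp=0,\qquad (J+T_{1k})u=0. \tag{9}$$
The tensor $p$ is totally symmetric, and $u$ is symmetric in its first $k-1$ slots.

Interchanging slots $1$ and $k$ in $Jp=0$ gives $\sum_{i<k}T_{ik}p=0$. By the symmetries of $u$ and $p$, the numbers $\langle u,T_{ik}p\rangle$ with $i<k$ are all equal. Hence
$$\langle u,T_{1k}p\rangle=0. \tag{10}$$

For $2\le j\le k-1$, interchanging slots $1$ and $j$ fixes both $u$ and $p$. Using $Jp=0$, then this symmetry, and then (7), we find
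$$
\begin{aligned}
\langle u,JT_{1k}p\rangle
&=\sum_{j=2}^{k-1}\langle u,[T_{1j},T_{1k}]p\rangle\\
&=\frac12\sum_{j=2}^{k-1}\langle u,[T_{1j},T_{1k}+T_{jk}]p\rangle=0.
\end{aligned}\tag{11}
$$

Finally, pair the second equation of (9) with $T_{1k}p$. Self-adjointness and (11), followed by Lemma 6 and (10), give
$$0=\langle u,(J+T_{1k})T_{1k}p\rangle=\langle u,T_{1k}^2p\rangle=b\,\langle u,p\rangle=b\,\|p\|^2.$$
The last equality holds because $p$ is the orthogonal projection of $u$ onto the symmetric tensors. Since $b\ne0$, we conclude that $p=0$. ∎

## 6. Conclusion

**Proof of Theorem C.** If $L$ had a curved analogue, Proposition 4 would produce a vector that Proposition 7 rules out. ∎

**Proof of Theorem A and Corollary B.** The algebra $\mathfrak{so}(n+2,\mathbb C)$ is simple. The operator $L_\lambda$ goes from position $0$ to position $n$ of the BGG sequence, so its level is $n\geq 2$. Theorem C applies whenever $\lambda\neq0$. All other operators in Corollary B have curved analogues, by [GJMS] for $L_0$ and by [ES] otherwise. ∎

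**Almost Grassmannian structures.** The flat operator underlying [N] has level $4$ and trivial $\mathbb V$. Translation gives a flat operator of level $4$ for every irreducible $\mathbb V$. By Theorem C, Návrat's operator is the only member of this family that extends to all almost Grassmannian structures of the given type, with arbitrary torsion. The theorem makes no claim about operators defined only on a subclass, such as the torsion-free structures.

**Why the trivial representation is exceptional.** The proof uses only the first variation of $L_\theta$ at the flat structure. Nontriviality of $\mathbb V$ enters only through the constant $c$ in (6). That constant vanishes for the Paneitz operator, the critical GJMS operators and Návrat's operator, which is consistent with their existence.
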